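\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sp}{\mathbb S}
\newcommand{\LL}{\mathbb L}
\newcommand{\CC}{{}^*\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sS}{\mathsf S}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

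\begin{document}
\title[Minimal submanifolds in spheres and negative curvature]
{Minimal submanifolds in spheres and constant negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed hyperbolic manifold of dimension $n\ge3$ admits no
isometric minimal immersion into a round sphere, whatever the radius and the
codimension. For surfaces this is a theorem of Bryant. More generally, an
eigenmap from hyperbolic space to a sphere that is equivariant under a
cocompact lattice is constant. This determines all constant curvatures of
closed minimal submanifolds in spheres. It also shows that the hyperbolic
metric is not critical for any Laplace eigenvalue, even within its conformal
class. The proof magnifies the holomorphic extension of the eigenmap at a
random boundary point of the complex crown.
\end{abstract}

\maketitle

\section{Introduction}

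A basic problem in the theory of minimal submanifolds in spheres is to decide
which Riemannian metrics they carry. For surfaces it is usually approached
through an intrinsic equation. Lawson \cite{La} asked for all minimal surfaces,
in any codimension, that satisfy the spherical Ricci condition
$\Delta\log(1-K)=4K$. Tsouri and Vlachos \cite{TV} studied the same problem for
the Ricci-like condition $\Delta\log(1-K)=6K$. Such problems are hard because
the codimension is free, so that the Gauss equation says very little. On a
surface one can work through the higher normal bundles by means of holomorphic
Hopf differentials. This tool is missing in higher dimensions, where even the
simplest intrinsic condition leads to a difficult question:

\begin{quotation}
\textit{For which numbers $K$ does a unit sphere, of any dimension, contain a
closed immersed minimal $n$-manifold of constant sectional curvature $K$?}
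\end{quotation}

The positive values are $K=n/(k(k+n-1))$, $k\ge1$, and the corresponding
immersions were described by Calabi \cite{Ca} and by do Carmo and Wallach
\cite{dCW}. The value $K=0$ is attained by Clifford tori. So the question is
whether $K$ can be negative.

For $n=2$, Bryant \cite{Br} proved that it cannot, even locally. The
obstruction is a delicate one. Song \cite{So} constructed closed branched
minimal surfaces in spheres of growing dimension whose curvature tends to a
negative constant in the mean. Moreover, orbits of spherical vectors in unitary
representations give minimal immersions of every $\Hn$ into Hilbert spheres.
For $n\ge3$, Moore \cite{Mo} excluded $K<0$ in codimension at most $n-1$, and
Ivey and Landsberg \cite{IL} did so when the first normal spaces have constant
dimension at most $n-1$. We remove all such restrictions for closed manifolds:
\textit{no closed manifold of constant negative curvature and dimension
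$n\ge3$ admits an isometric minimal immersion into a sphere.}

Only part of the hypothesis is needed. An \emph{eigenmap} is a map $f$ into a
unit sphere with $\Delta f=-\lambda f$ for a constant $\lambda$. By Takahashi's
theorem \cite{Ta}, every homothetic minimal immersion is an eigenmap. Our main
result, Theorem \ref{main}, states that \textit{an eigenmap
$\Hn\to\Sp^{N-1}$, $n\ge3$, is constant if it is equivariant under an
orthogonal representation of a cocompact lattice.} In particular, on a closed
hyperbolic manifold no sum of squares of nonconstant eigenfunctions with a
common eigenvalue is constant. The proof uses the lattice, and we do not settle
the local problem for $n\ge3$.

The idea is the following. Eigenfunctions on $\Hn$ extend holomorphically to
the crown domain of Akhiezer and Gindikin \cite{AG}, whose boundary contains de
Sitter space. We magnify at a random point of de Sitter space and obtain an
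algebra of random holomorphic functions on the future tube, with an action of
the Lorentz group. The elements that transform nontrivially die out at infinity
in the tube, so they generate a proper ideal. On the other hand, an eigenmap
belongs to an algebraic family that remains finite dimensional under
magnification. We resolve the singularities of this family and expand the
identity $|df|^2=\lambda$ in its Lorentz invariant directions. The result is
that the ideal contains $1$.

The use of the boundary of the crown to study automorphic functions goes back
to Bernstein and Reznikov \cite{BR} and to Kr\"otz and Stanton \cite{KS}. Our
Lemma \ref{rational} follows Margulis' proof of superrigidity, as presented in
\cite{Z}. The observation that this method applies in rank one, given
invariance under a subgroup $SO(m,1)$, is due to Bader, Fisher, Miller and
Stover \cite{BFMS}, and for $n=3$ also to Margulis and Mohammadi \cite{MM}.

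Section 2 contains notation and basic facts, and Section 3 a rigidity property
of equivariant maps on de Sitter space. In Section 4 we construct the limits at
the boundary of the crown. In Section 5 we restrict them to null lines, and in
Section 6 we deduce a finite generation statement. The main theorem is proved
in Section 7, and its geometric consequences are given in the last section.

\section{Preliminaries}

Let $n\ge3$ and let $e_0,\dots,e_n$ be an orthonormal basis of $\R^{n,1}$ with
$e_0\in\Hn$. Let $G=\mathrm{Spin}(n,1)$ be the connected double cover of
$SO_0(n,1)$. Its complexification $G_\C$ is simply connected. The stabilizers
of $e_n$ in $G$ and $G_\C$ are denoted by $H$ and $H_\C$, so that $G/H$ is de
Sitter space. We write $\g=\h\oplus\q$ and identify $\q$ with the Minkowski
space $e_n^\perp$ by $Y\mapsto-Ye_n$. The \emph{future tube} is
\[
\T=\{z\in\q_\C:\im z\text{ is future timelike}\},
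\]
and $|\im z|$ stands for the Lorentzian length.

Until the end of Section 7, $\Gamma\subset G$ is a cocompact lattice,
$\rho\colon\Gamma\to O(N)$ is a representation, and
$f=(f_1,\dots,f_N)\colon\Hn\to\R^N$ has linearly independent components and
satisfies
\begin{equation}\label{eigen}
\Delta f=-\lambda f,\qquad |f|^2=1,\qquad \lambda>0,
\end{equation}
as well as $f\circ\gamma=\rho(\gamma)f$ for $\gamma\in\Gamma$. Note that
$|df|^2=\lambda$. Our aim is to reach a contradiction.

\begin{lemma}\label{local}
For each $j$, the trace-free symmetric part of $\nabla^jf$ has constant length.
Every solution of \eqref{eigen} on a ball in $\Hn$ extends to $\Hn$.
\end{lemma}

\begin{proof}
Expand a local solution in polar coordinates as $\sum_j\varphi_j(r)P_j$. Here
$P_j$ is a vector of spherical harmonics of degree $j$, and
$\varphi_j(r)=r^j+\cdots$ solves the radial equation. Then
$\sum_j\varphi_j(r)^2\|P_j\|^2=1$, which determines the numbers $\|P_j\|$
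recursively. Thus they depend neither on the solution nor on the center. This
gives the first claim, since $P_j$ represents the trace-free symmetric part of
the $j$-th derivative at the center. Comparison with $f$ shows that the series
converges in $L^2$, with norm one, on every geodesic sphere. Its sum is the
required extension.
\end{proof}

The \emph{crown} is
\[
\Xi=\{w\in\C^{n+1}:\langle w,w\rangle=-1,\
\operatorname{Re}w\text{ is future timelike}\}.
\]
We put $w_0=ie_n$, $\hat\Xi=\{x\in G_\C:xw_0\in\Xi\}$ and
$x_t=\exp(ie^{-t}e_0)$. Then
\[
x_tw_0=\sin(e^{-t})e_0+i\cos(e^{-t})e_n,
\]
and each $G$-orbit in $\Xi$ contains exactly one such point with
$e^{-t}\le\pi/2$. The real part of $\exp(\e z)w_0$ is $\e\im z+O(\e^2)$. Hence,
for $z$ in a compact subset of $\T$ and large $T$,
\begin{equation}\label{polar}
\exp(e^{-T}z)=g'x_{t(z)}h,\qquad t(z)=T-\log|\im z|+o(1),
\end{equation}
where $g'\in G$ and $h\in H_\C$ stay in compact sets.

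A holomorphic function $a$ on $\Xi$ is called \emph{moderate} if for each
compact set of $g\in G$ there is a bound $|a(gx_tw_0)|\le Ce^{Ct}$, $t\ge0$. An
eigenfunction on $\Hn$ of at most exponential growth is the Poisson transform
of a distribution \cite{OS}. The Poisson kernel is a power of
$-\langle w,b\rangle$, where $b$ runs over a compact section of the future
light cone. The real part of $-\langle gx_tw_0,b\rangle$ is at least a constant
times $e^{-t}$. Thus every such eigenfunction extends to a moderate function.
By cocompactness, this applies whenever the $\Gamma$-translates of the
eigenfunction span a finite dimensional space.

We identify $\Gamma\backslash G$ with a relatively compact fundamental domain
$\F$ of measure one with null boundary. Let $W$ be a finite dimensional unitary
$\Gamma$-module. The representation of $G$ on the $\Gamma$-equivariant $L^2$
maps $G\to W$ has a spectral gap, since $\Gamma$ is cocompact. This property
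passes to a nonamenable discrete subgroup of $H$ (see \cite{Ne,Sh}). So there
is a finite set $\Sigma\subset H$ such that
\begin{equation}\label{gap}
\|\phi-\phi_0\|_2^2\le C\sum_{h\in\Sigma}\|\phi(\,\cdot\,h)-\phi\|_2^2,
\end{equation}
where $\phi_0$ is the projection of $\phi$ onto the constant maps.

Limits in the index $j$ are taken along a fixed nonprincipal ultrafilter, and
$\CC$ denotes the field of complex sequences modulo this ultrafilter. Let
$\Omega$ be the Loeb probability space \cite{Lo} of sequences $\omega=(g_j)$ in
$\Gamma\backslash G$. The group $H$ acts on it on the right, and we put
$g(\omega)=\lim g_j$. If the laws of measurable maps $\phi_j$ from
$\Gamma\backslash G$ to a Polish space converge weakly, then $\lim\phi_j(g_j)$
exists almost surely and has the limit law. Every bounded measurable function
on $\Omega$ is such a limit of uniformly bounded functions. Consequently,
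\eqref{gap} also holds on $\Omega$.

\section{Equivariant maps on de Sitter space}

We shall use countably many finite dimensional complex $\Gamma$-modules, which
we place in one increasing sequence. For a member $E$ of this sequence, let
$\sG$ be the real Zariski closure of $\Gamma$ in $G\times GL(E)$. By the Borel
density theorem, $\sG$ projects onto $G$. Let $\sN$ be the kernel of this
projection and $\sH$ the preimage of $H$.

By Levi's theorem the projection has a section on the level of Lie algebras,
and the section can be lifted step by step along the sequence. It integrates to
a homomorphism $g\mapsto g_*$, so that
\[
\sG=\sN\rtimes G_*,\qquad\sH=\sN\rtimes H_*.
\]
We write $x_*$ and $Y_*$ for the resulting actions of $x\in G_\C$ and
$Y\in\g_\C$. By Zariski density, they respect all $\Gamma$-equivariant
multilinear maps between our modules. They are trivial on unitary modules. On a
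$G$-module restricted to $\Gamma$, they are the original actions.

\begin{lemma}\label{rational}
Let $\sS\subset\sH$ be a real algebraic subgroup. If the projection
$\sG/\sS\to G/H$ has a measurable $\Gamma$-equivariant section $\phi$, then
$\sS=\sH$.
\end{lemma}

\begin{proof}
Fix a null vector $\ell\in\q$ and let $U=\exp\R\ell$. Let $A\subset H$ be a
group of boosts that dilates $\ell$, and let $U'\subset H$ be the unipotent
group that fixes $\ell$. The group $U'$ is normalized by $AU$, and it is
noncompact because $n\ge3$.

For $g\in G$, consider the measurable map $\phi_g(b)=\phi(gbH)$ on $AU$. We
have $\phi_{\gamma gu}=\gamma\phi_g$ for $\gamma\in\Gamma$ and $u\in U'$. The
$\sG$-orbits in the space of such maps are locally closed
\cite[Proposition 3.3.1]{Z}, and $U'$ is ergodic on $\Gamma\backslash G$. So
almost all $\phi_g$ lie in one orbit. By \cite[Proposition 3.5.2]{Z}, almost
every $\phi_g$ is then an orbit map for a continuous homomorphism from $AU$ to
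a real algebraic group, namely the normalizer of the stabilizer of $\phi_g$
modulo that stabilizer. As $U$ is the commutator group of $AU$, its image is
unipotent. Hence $\phi$ is rational along almost every null line
$s\mapsto g(e_n-s\ell)$ of de Sitter space.

Stereographic projection onto Minkowski space is birational and preserves null
lines. By Fubini's theorem, we can choose a null basis of Minkowski space such
that $\phi$ is rational along almost every coordinate line. A measurable map
with this property agrees almost everywhere with a rational map
\cite[Theorem 3.4.4]{Z}. By Zariski density that map is $\sG$-equivariant.
Therefore $\sH$ has a fixed point in $\sH/\sS$.
\end{proof}

\begin{proposition}\label{fixed}
Let $\mathrm{Gr}$ be the space of linear subspaces of a finite dimensional
algebraic $\sH$-module, and let $S\colon\Omega\to\mathrm{Gr}$ be measurable.
Suppose that for each $h\in H$, almost surely,
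\begin{equation}\label{cocycle}
S(\omega)=g_*^{-1}\gamma g'_*\,S(\omega h),
\end{equation}
where $g=g(\omega)$, $g'=g(\omega h)$ and $gh=\gamma g'$. Then $S$ is almost
surely equal to one $\sH$-invariant subspace.
\end{proposition}

\begin{proof}
Let $\nu_g$ be the conditional law of $S$ given $g(\omega)=g$. The action of
$\sH$ on probability measures on $\mathrm{Gr}$ has locally closed orbits and
real algebraic stabilizers \cite[\S3.2]{Z}. Since $H$ is ergodic on
$\Gamma\backslash G$, almost all $\nu_g$ lie in one orbit $\sH/\sS$. By
\eqref{cocycle}, the formula $\phi(\gamma gH)=\gamma g_*\nu_g$, $g\in\F$,
defines a section as in Lemma \ref{rational}. Thus the $\nu_g$ are almost all
equal to one $\sH$-invariant measure $\nu$.

By Poincar\'e recurrence, unipotent and $\R$-diagonalizable one-parameter
subgroups fix the support of $\nu$ pointwise. Such subgroups generate $H_*$ and
a cocompact normal subgroup $\sN^+$ of $\sN$. The group $G$ acts trivially on
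the compact Lie group $\sN/\sN^+$. Hence there is a homomorphism
$\theta\colon\sG\to\sN/\sN^+$, trivial on $G_*$, such that
$S(\omega)=\theta(\gamma)S(\omega h)$. Compose $S$ with any continuous
equivariant map from the support of $\nu$ to a finite dimensional
$\sN/\sN^+$-module. By \eqref{gap} the result is constant. These maps separate
points by the Peter--Weyl theorem, so $S$ is constant.
\end{proof}

\section{Limits at the boundary of the crown}

Let $\RR$ be an algebra of moderate functions that contains the $f_i$, is
stable under Killing fields, and is an increasing union of a sequence of finite
dimensional $\Gamma$-modules. Here $\gamma a=a\circ\gamma^{-1}$. One example is
the algebra generated by the $f_i$ and their iterated Killing derivatives. For
$a\in\RR$ we define
\[
\tilde a(x)=(x_*a)(xw_0),\qquad x\in\hat\Xi.
\]
The map $a\mapsto\tilde a$ is a homomorphism, and we denote its image by $\M$.
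It contains the functions $f_i(xw_0)$, which we again call $f_i$. Elements
$Y\in\g_\C$ act on $\M$ as left invariant vector fields, since $Y\tilde a$ is
the image of the sum of $Y_*a$ and the Killing derivative of $a$ along $Y$.

For $\gamma\in\Gamma$ and $h\in H_\C$ we have
\begin{equation}\label{transf}
\tilde a(\gamma xh)=\big(\kappa(\gamma,x)h_*a\big)^{\sim}(x),\qquad
\kappa(\gamma,x)=x_*^{-1}\gamma^{-1}\gamma_*x_*.
\end{equation}
The elements $\gamma^{-1}\gamma_*$ are Zariski dense in $\sN$, and $x_*$
normalizes the complex linear span of $\sN$. So for each $x$ the operators
$\kappa(\gamma,x)$ have the same span as $\sN$. It follows that $\sH$ preserves
the kernel of $a\mapsto\tilde a$. Thus $\M$ is the union of a sequence of
finite dimensional $\sH$-modules, which we call \emph{blocks}. We take
$E_0=\operatorname{span}_\C\{f_i\}$ as the first block.

Fix a block $E$ and a basis $\sigma_1,\sigma_2,\dots$ of the algebra spanned by
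$\sH$ in $\operatorname{End}E$. For $a\in E$ and $0<p\le1$ we put
\[
[a]=\Big(\sum_l|\sigma_la|^2\Big)^{1/2},\qquad
I_t(a)=\int_\F[a]^p(gx_t)\,dg.
\]
Then $I_t^{1/p}$ is a quasi-norm on $E$, and each $\sigma_l$ is bounded for it,
uniformly in $t$. By \eqref{polar} and \eqref{transf}, for $z$ in a compact set
and large $T$,
\begin{equation}\label{Psi}
\Psi(z):=\int_\F[a]^p\big(g\exp(e^{-T}z)\big)\,dg=e^{O(p)}I_{t(z)}(a).
\end{equation}
The implied constant is independent of $a$, $p$ and $T$.

\begin{lemma}\label{variance}
There are $C,c>0$ and $L\in\mathbb N$, depending only on $E$, such that the
following hold for $p\le c$, $a\in E$ and large $T$.

(i) If $T\le t\le T+L$, then $I_T(a)\le e^{Cp}I_t(a)$.

(ii) If $I_{T+L}(a)\le(1+c)I_T(a)$, then the supremum of
$[a]^p(g\exp(e^{-T}z))$ over a fixed ball $B\Subset\T$ is at least $I_T(a)/4$
for a set of $g\in\F$ of measure at least $1/2$.
\end{lemma}

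\begin{proof}
Take $\Sigma$ from \eqref{gap} for $W=\C$. Choose a ball $B$ and a convex open
set $B'\Subset\T$ that contains $B$ and $hB$ for all $h\in\Sigma$. Let
$\eta\ge0$ be a cutoff function on $\T$ equal to one on $B'$. After a dilation
we have $T\le t(z)\le T+L$ on the support of $\eta$, for a suitable $L$.

The function $\Psi$ is plurisubharmonic. On the line $z=ie_0+\zeta(e_1+ie_2)$
we have $t(z)=T-\frac12\log(1-|\zeta|^2)+o(1)$, and $t(z)=T$ at $\zeta=0$. The
maximum principle on the component of $\{t(z)<t\}$ that contains $\zeta=0$,
together with \eqref{Psi}, gives (i).

For (ii), normalize $I_T(a)=1$. By (i) and \eqref{Psi}, $\Psi=1+O(c)$ on the
support of $\eta$. The function $\psi(g,z)=[a]^{p/2}(g\exp(e^{-T}z))$ is
subharmonic in $z$, so that $\Delta_z\psi^2\ge2|\nabla_z\psi|^2$ for the
Euclidean Laplacian. Hence
\[
2\int_\F\int_{B'}|\nabla_z\psi|^2\le\int(\Psi-1)\Delta_z\eta=O(c).
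\]
Let $\psi_B(g)$ be the mean of $\psi(g,\cdot)$ over $B$, viewed as a function
on $\Gamma\backslash G$. By \eqref{transf},
$\psi_B(gh)=e^{O(p)}\psi_{hB}(g)$. The Poincar\'e inequality on $B'$ now gives
\[
\|\psi_B\|_2^2=1+O(c),\qquad
\|\psi_B(\,\cdot\,h)-\psi_B\|_2^2=O(c)\quad(h\in\Sigma).
\]
By \eqref{gap}, $\|\psi_B-1\|_2^2=O(c)$. For small $c$ this proves (ii).
\end{proof}

Given $T_j\to\infty$, put $\e=(e^{-T_j})\in\CC$. An element
$a=(a_j)\in E\otimes\CC$ is called \emph{finite} if the limit
\[
\iota_\omega(a)(z)=\lim a_j\big(g_j\exp(\e_jz)\big)
\]
exists locally uniformly on $\T$ for almost every $\omega=(g_j)$.

Consider a sequence of Hermitian norms $\|\cdot\|_j$ on $E$ for which each
$\sigma_l$ is uniformly bounded. Let $\bar E$ be the space of sequences with
$\lim\|a_j\|_j<\infty$, modulo those with $\lim\|a_j\|_j=0$. It is an algebraic
$\sH$-module of the same dimension as $E$.

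\begin{lemma}\label{kernel}
Suppose that every sequence of bounded norm is finite, so that $\iota_\omega$
is defined on $\bar E$.

(i) The kernel of $\iota_\omega$ is almost surely equal to one $\sH$-submodule.

(ii) The joint law of $g(\omega)$ and $\iota_\omega$ is invariant under real
translations of $z$.

(iii) If $a$ has bounded norm and $Y\in\q_\C$, then $\e Ya$ is finite and
$\iota_\omega(\e Ya)=\partial_Y\iota_\omega(a)$.
\end{lemma}

\begin{proof}
In the notation of \eqref{cocycle}, formula \eqref{transf} gives
\begin{equation}\label{lorentz}
\iota_{\omega h}(a)(z)=\iota_\omega(g_*^{-1}\gamma g'_*a)(hz).
\end{equation}
So (i) follows from Proposition \ref{fixed}. For bounded $y,z\in\q_\C$ we have
\[
\exp(\e y)\exp(\e z)=\exp\big(\e(y+z)+O(\e^2)\big)h,
\]
where $h\in H_\C$ tends to the identity. This gives (iii). Together with the
invariance of Haar measure, it also gives (ii).
\end{proof}

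\begin{proposition}\label{limits}
The $T_j$ can be chosen so that every block has norms as in Lemma \ref{kernel}
for which $\iota_\omega$ is almost surely injective on $\bar E$.
\end{proposition}

\begin{proof}
For large $t\in\mathbb N$, let
$v(t)=-\log\operatorname{vol}\{a\in E:I_t(a)\le1\}$. Lemma \ref{variance}(i)
and moderate growth give $v(t+1)\ge v(t)-C_1$ and $v(t)\le C_1t$, with $C_1$
independent of $p$. Call $T$ \emph{$K$-good} if
\[
v(T+s)\le v(T)+Ks\quad\text{for all }s\in\mathbb N.
\]
Apply the one-sided maximal inequality to the nondecreasing function
$v(t)+C_1t$. For large $K$, it shows that the integers that are not $K$-good
have upper density at most $C_E/K$, where $C_E$ is independent of $p$.

Choose $K=K_E$ for each block so that $\sum_EC_E/K_E<1$. Then choose $p=p_E$,
as specified below. We can now take $T_j$ to be good for the first $j$ blocks.
For the rest of the proof we use only the weaker property
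\begin{equation}\label{good}
\lim\big(v(T_j+s)-v(T_j)\big)\le2Ks\quad\text{for all }s\in\mathbb N.
\end{equation}

Each $I_t^{1/p}$ is equivalent to a Hermitian norm, with a constant that
depends only on $p$ and $\dim E$. Let $\|\cdot\|_j$ be such a norm for $t=T_j$.
By Lemma \ref{variance}(i), the unit ball at time $T_j+s$ lies in $e^{Cs}$
times the unit ball at time $T_j$. Comparing volumes, we obtain from
\eqref{good}
\begin{equation}\label{growth}
\lim I_{T_j+s}(a_j)\le C_p\,e^{pK's}\lim I_{T_j}(a_j),
\end{equation}
with $K'$ independent of $p$. We take $p\le c$ so small that
$e^{pK'L}<1+c$ and $Cp<1$.

By \eqref{Psi}, \eqref{growth} and the mean value inequality, sequences of
bounded norm are finite. Let $\|a_j\|_j=1$. By \eqref{growth}, the hypothesis
of Lemma \ref{variance}(ii) holds at time $T_j+mL$ for some fixed $m$. By Lemma
\ref{variance}(i), the numbers $I_{T_j+mL}(a_j)$ are bounded away from zero.
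Hence some $\iota_\omega(\sigma_la)$ is nonzero with positive probability. By
Lemma \ref{kernel}(i), $a$ does not lie in the kernel.
\end{proof}

We fix these $T_j$. An element of a block is then finite exactly when its norm
is bounded. Let $\bar\M$ be the algebra of finite elements of $\M\otimes\CC$
modulo those with zero limit. It is the union of the spaces $\bar E$, and
$\iota_\omega$ almost surely embeds it in the algebra of holomorphic functions
on $\T$. In particular, $\bar\M$ is a domain.

Let $\LL$ be the field of fractions of $\M\otimes\CC$. Every nonzero element of
$\M\otimes\CC$ is a $\CC$-multiple of a finite element with nonzero limit.
Therefore the quotients $a/b$ of finite elements with $\iota_\omega(b)\ne0$
form a valuation ring $\OO\subset\LL$. Its residue field $\bar\LL$ is the field
of fractions of $\bar\M$. The derivations in $\h$ and $\e\q$ preserve $\OO$ and
its maximal ideal.

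\begin{proposition}\label{proper}
The ideal of $\bar\M$ generated by $\h\bar\M$ is proper.
\end{proposition}

\begin{proof}
Suppose that $1=\sum_l(X_la_l)b_l$ in $\bar\M$, with $X_l\in\h$. Choose a block
$E$ that contains $1$ and representatives of all the factors and products. Let
$\mathbf a(z)$ be the random vector obtained by applying $\iota_\omega$ to a
basis of $\bar E$. For $0<q\le p/2$, set
\[
\Psi_q(y)=\mathbb E\big(1+|\mathbf a(x+iy)|^2\big)^q.
\]
This plurisubharmonic function is independent of $x$, so it is convex in $y$.
By \eqref{Psi} and Lemma \ref{variance}(i), $\Psi_q(ry)=O(r^{Cp})$ as
$r\to\infty$, and $Cp<1$. Thus $\Psi_q(ry)$ is nonincreasing in $r$.

It follows that the laws of $\mathbf a(rz)$, $r\ge1$, are tight. Let
$\mathbf a'$ be a limit in law as $r\to\infty$. For $q=p/4$ we have uniform
integrability, so $\mathbb E(1+|\mathbf a'|^2)^q$ is constant on each
half-plane $\{x+\zeta y:\im\zeta>0\}$. Then the subharmonic function
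$(1+|\mathbf a'|^2)^q$ is almost surely harmonic there, which forces
$\mathbf a'$ to be constant there. As $x$ and $y$ vary, we see that
$\mathbf a'$ is almost surely constant on $\T$.

By a diagonal argument, $\mathbf a'$ is realized by the limit $\iota'_\omega$
formed with the same norms $\|\cdot\|_j$ and with times $T_j-\log r_j$, where
$r_j\to\infty$ slowly. The kernel of $\iota'_\omega$ in $\bar E$ has
codimension one, and it is an $\h$-submodule by Lemma \ref{kernel}(i). Since
$\h=[\h,\h]$, it contains $\h\bar E$. The element $1-\sum_l(X_la_l)b_l$ is zero
in $\bar E$. Applying $\iota'_\omega$ to it gives $1=0$.
\end{proof}

\section{The limits along null lines}

By the Takagi factorization of complex symmetric matrices, $E_0\otimes\CC$ has
a basis $u_1,\dots,u_N$, orthonormal for the norms of Proposition \ref{limits},
such that
\begin{equation}\label{takagi}
\sum_if_i\otimes f_i=\sum_i\mu_i\,u_i\otimes u_i,\qquad
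\mu_1\ge\dots\ge\mu_N>0,
\end{equation}
with $\mu_i\in\CC$. Put $F=(\iota_\omega(u_1),\dots,\iota_\omega(u_N))$. Its
components are almost surely linearly independent. A complex line that meets
$\T$ is called \emph{degenerate} if the components of $F$ become linearly
dependent on it.

\begin{proposition}\label{null}
Almost surely, almost every point of $\T$ lies on no degenerate null line.
\end{proposition}

\begin{proof}
The group $G_*$ acts trivially on $E_0$. By \eqref{lorentz} and Lemma
\ref{kernel}(ii), the law of $(g,F)$ modulo $\Gamma$ is invariant under the
Poincar\'e group $H\ltimes\q$. Fix independent future null vectors
$\ell_+,\ell_-$, and let $L_0=i\ell_-+\C\ell_+$.

\smallskip
\emph{Step 1. Almost surely $L_0$ is not degenerate.}
The spectral type of the translations is quasi-invariant under $H$. For
$\xi\ne0$, the set of $h\in H$ with $h\xi\perp\ell_+$ is null. So the spectral
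type gives no mass to $\ell_+^\perp\smallsetminus\{0\}$, and every random
variable invariant under $\R\ell_+$ is invariant under $\q$. Apply this to the
space of linear relations among the components of $F|_{L_0}$. Any such relation
then holds on $\q+i(\ell_++\ell_-)$, and hence on $\T$. So it is trivial.

\smallskip
\emph{Step 2. Almost surely no line through $i\ell_-$ is degenerate.}
Choose a closed disc $D\subset L_0\cap\T$ in the interior of a ball
$B\Subset\T$, and put
\[
\beta(F)=\min_{0\ne b\in\C^N}\frac{\sup_D|b\cdot F|}{\sup_B|b\cdot F|}.
\]
This is a continuous function of the span of the components. Let $\alpha_s$ be
the linear map with eigenvalues $e^{-2s},e^{-s},1$ on $\ell_+$,
$\{\ell_+,\ell_-\}^\perp$, $\ell_-$. It is $e^{-s}$ times a boost, so
$\beta(F\circ\alpha_s)$ has the same law as $\beta(F(e^{-s}\,\cdot))$.

The function $v_\infty(s)=\lim(v(T_j+s)-v(T_j))$ for the block $E_0$ is at most
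$Ks$. Hence there are integers $s_k\to\infty$ with
$v_\infty(s_k+s)-v_\infty(s_k)\le2Ks$ for all $s\in\mathbb N$. If
$k(j)\to\infty$ slowly, the times $T_j+s_{k(j)}$ satisfy \eqref{good}. So
Proposition \ref{limits} for $E_0$ and Step 1 apply to them. Consequently, a
subsequence of the laws of $\beta(F\circ\alpha_{s_k})$ converges to a law with
no atom at zero. The event $\beta(F\circ\alpha_s)\to0$ therefore has
probability zero.

Suppose that $i\ell_-+\C\xi$ is degenerate. Since it meets $\T$, the
$\ell_+$-component of $\xi$ is nonzero. Its images under $\alpha_s^{-1}$ thus
converge to $L_0$, and they are degenerate for $F\circ\alpha_s$. Cauchy's
estimate gives $\beta(F\circ\alpha_s)\to0$. This proves Step 2.

\smallskip
\emph{Step 3.}
The Poincar\'e group is transitive on the smooth part $\{\im z\ne0\}$ of
$\partial\T$. By Step 2 and Fubini's theorem, almost surely the degenerate
lines meet it in a null set.

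The pairs $(z,[\xi])$ for which $z+\C\xi$ is a degenerate null line form an
analytic set. Suppose that its projection to $\T$ has positive measure. By
Sard's theorem, it has a local holomorphic section $\xi(z)$. Let $z$ range over
a small piece of a hyperplane transverse to $\xi$. For fixed $z$, the Jacobian
of $(z,\zeta)\mapsto z+\zeta\xi(z)$ is a nonzero polynomial in $\zeta$. The
line $z+\C\xi(z)$ meets $\partial\T$ in infinitely many points. They all lie in
the smooth part, because the real and imaginary parts of a null vector span no
timelike vector. Hence degenerate lines cover a neighborhood of a smooth
boundary point. This is a contradiction.
\end{proof}

\section{Finite generation}

Let $\A\subset\M$ be the algebra generated by the $f_i$ and their iterated
derivatives under $\g$. Let $\Bbbk\subset\CC$ be the field generated over $\C$
by $\e$, the $\mu_i$, and the coefficients of the $u_i$ in the basis $f_l$. Let
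$\K\subset\LL$ be the field of fractions of $\A\otimes\Bbbk$.

Choose a basis $Y_1,\dots,Y_n$ of $\q_\C$ for which the vectors $Y_\alpha w_0$
are orthonormal, and put $D_\alpha=\e Y_\alpha$. We have $\h u_i=0$,
$[\h,\q]\subset\q$ and $[D_\alpha,D_\beta]\in\e^2\h_\C$. So the $D_\alpha$
commute on the derivatives of $u_i$, up to $\C[\e]$-combinations of derivatives
of lower order.

The numbers $\mu_i$ may have different orders of magnitude. The next lemma
deals with this.

\begin{lemma}\label{noether}
Let $R_0$ be a Noetherian subring of a field, and let $\mu_1,\dots,\mu_N$ be
nonzero elements of the field with $\mu_{l+1}/\mu_l\in R_0$. Let $X_i^m$, for
$1\le i\le N$ and $m\ge0$, be finite subsets of the field, and put
\[
S_l^m=R_0[X_i^{m'}:i\le l,\ m'<m].
\]
If $\mu_iX_i^m\subset\sum_l\mu_lS_l^m$ for all $i$ and all large $m$, then the
$X_i^m$ generate a finitely generated $R_0$-algebra.
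\end{lemma}

\begin{proof}
We may assume that $\mu_1=1$. We are free to adjoin finitely many $X_i^m$ to
$R_0$, so we may assume the inclusion for all $m$. Put
$J^m=\sum_{l\ge2}\mu_lS_l^m$. Then $R_0+J^m$ is a ring, and induction on $m$
shows that it contains $S_1^m$ and $X_1^m$. This settles the case $N=1$.

For $i\ge2$ and $x\in X_i^m$, we can write $\mu_ix\in b_x+J^m$ with
$b_x\in R_0$. Each $b_x/\mu_2$ is a polynomial over $R_0$ in the elements of
finitely many of our sets. Finitely many $b_x$ generate the ideal of $R_0$
generated by all of them. So, after enlarging $R_0$ once more, all $b_x$ lie in
$\mu_2R_0$. Then $\mu_iX_i^m\subset J^m$ for $i\ge2$, and also
$\mu_2X_1^m\subset J^m$. We merge $X_1^m$ into $X_2^m$ and use induction on
$N$.
\end{proof}

\begin{proposition}\label{model}
(i) There is a finitely generated $\C$-algebra $R\subset\OO$, with field of
fractions $\K$, that contains $\e$, the $u_i$ and the $\mu_i/\mu_1$, and is
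stable under $\h$ and the $D_\alpha$.

(ii) The algebra $\A$ becomes finitely generated after one nonzero element is
inverted.
\end{proposition}

\begin{proof}
Let $P$ run over an orthonormal basis of the harmonic polynomials of degree
$j$, and form $P(D)$ with symmetrized products. By \eqref{eigen},
\eqref{takagi} and Lemma \ref{local},
\begin{equation}\label{system}
\sum_\alpha D_\alpha^2(\mu_iu_i)=-\lambda\e^2\mu_iu_i,\qquad
\sum_{i,P}\mu_i\big(P(D)u_i\big)^2\in\Bbbk.
\end{equation}
Let $X_i^m$ be the set of $D$-derivatives of $u_i$ of order $m$. We take
$j\le J<m$ and differentiate \eqref{system} up to order $m$. The result is a
linear system for the elements of the sets $\mu_iX_i^m$, with right-hand sides
in
\[
\sum_l\mu_l\,\C[\e][X_l^{m'}:m'<m].
\]
Its rows are obtained by multiplying the following vectors by monomials in
$\xi$: the standard basis vectors of $\C^N$ times $\sum_\alpha\xi_\alpha^2$,
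and
\[
\Big(\sum_PP(\xi)\,P(D)u_i\Big)_{1\le i\le N},\qquad 0\le j\le J.
\]

For null $\xi$, the limit of the last vector is a nonzero multiple of
$\partial_\xi^jF$. Choose $\omega$ and $z$ as in Proposition \ref{null}. For
large $J$, the vectors $\partial_\xi^jF(z)$, $j\le J$, span $\C^N$ for every
null $\xi\ne0$. By the Nullstellensatz, the limits of the rows span all
homogeneous elements of $\C[\xi]^N$ of some degree $m_0>J$. So the system of
order $m_0$ has full column rank, with a maximal minor $d$ that is a unit of
$\OO$.

Let $R_0\subset\OO$ be generated by $d^{-1}$, $\e$, the $\mu_{l+1}/\mu_l$, the
$X_i^m$ with $m\le J$, and finitely many generators of the field $\Bbbk$ chosen
in $\OO$. Cramer's rule expresses every monomial vector of degree $m_0$ as an
$R_0$-combination of rows. Multiplying these identities by monomials, we obtain
\[
\mu_iX_i^m\subset\sum_l\mu_lR_0[X_l^{m'}:m'<m]\qquad(m\ge m_0).
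\]
By Lemma \ref{noether}, the algebra $R$ generated by $R_0$ and all $X_i^m$ is
finitely generated. It has the properties stated in (i).

The rank of the system does not change when $u_i,D_\alpha$ are replaced by
$f_i,Y_\alpha$. After inverting a maximal minor, we can thus express each
derivative of $f$ of order at least $m_0$ as a polynomial in lower ones. This
proves (ii).
\end{proof}

\section{Equivariant eigenmaps}

We first place $f$ in a family. Choose $x\in G_\C$ with $xw_0=e_0$. Restriction
to $Gx$ identifies $\A$ with the complexification of the real algebra generated
by the functions $f_i(ge_0)$ on $G$ and their derivatives. By Proposition
\ref{model}(ii), after inverting a real element we obtain the coordinate ring
of a smooth real variety, on which $\g$ acts by vector fields. Evaluation at a
generic $g_0\in G$ is a real point of this variety. Let $c$ be real analytic
coordinates centered at that point.

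Integrating the vector fields, we obtain an analytic family $f^c$ of maps
defined near $g_0e_0$, with $f^0=f$. Each $f^c$ satisfies all polynomial
relations among the derivatives of $f$, and in particular \eqref{eigen}. By
Lemma \ref{local}, $f^c$ extends to $\Hn$, and hence to $\Xi$. The family is
jointly holomorphic near $(0,g_0e_0)$, and holomorphic on $\Xi$ for each small
real $c$. By the cross theorem for separately holomorphic functions \cite{JP},
it is holomorphic near $\{0\}\times\Xi$. We write
\[
f^c=\sum_\beta f_\beta\,c^\beta.
\]

The maps $\rho(\gamma)f^c\circ\gamma^{-1}$ satisfy the same relations. So for
small $c$ they are again members $f^{\gamma c}$ of the family, with
$\gamma0=0$. This makes each finite jet space of $\C[[c]]$ a $\Gamma$-module,
and the series $f^c$ is $\Gamma$-invariant. Hence the components of the
$f_\beta$ are eigenfunctions that lie in finite dimensional $\Gamma$-modules.
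Likewise, the maps $f^c\circ\exp(sY)$ belong to the family for small $s$. This
gives a $\Gamma$-equivariant linear map $Y\mapsto\hat Y$ from $\g$ to the
derivations of $\C[[c]]$, such that $\hat Yf^c$ is the Killing derivative of
$f^c$ along $Y$.

\emph{From now on, $\RR$ is the algebra generated by the components of all
$f_\beta$ and their iterated Killing derivatives.} We include the jet spaces of
$\C[[c]]$ among the modules of Section 3, and apply Sections 4--6 with this
choice of $\RR$.

For $a\in\A$, let $a^c$ be the same differential polynomial evaluated on $f^c$,
and put $\tau(a)(x)=x_*^{-1}(a^c(x))\in\C[[c]]$. Then $\tau$ is a homomorphism.
The invariance of the series $f^c$ gives
$\tau(f)=\sum_\beta\tilde f_\beta c^\beta$. Moreover,
\begin{equation}\label{tau}
\tau(Ya)=(Y+Y_*)\tau(a)=\hat Y\tau(a),\qquad Y\in\g,
\end{equation}
where $Y$ acts on the coefficients, while $Y_*$ and $\hat Y$ act on $\C[[c]]$.
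The first equality is the product rule. For the second, note that the left
invariant field $Y$ agrees at $x$ with the Killing field
$\operatorname{Ad}_xY$, and that
$(\operatorname{Ad}_xY)^{\wedge}=x_*\hat Yx_*^{-1}$. In particular,
$\tau(\A)\subset\M[[c]]$.

Choose a transcendence basis $b_l$ of $\Bbbk$ over $\C$, and new variables
$c'_l$ on which $\g$ acts trivially. Setting $\tau(b_l)=b_l+c'_l$ extends
$\tau$ to a homomorphism
\[
\tau\colon\K\to\LL[[c,c']],\qquad\tau(\Bbbk)\subset\Bbbk[[c']].
\]
Its constant term is the inclusion, and \eqref{tau} still holds. Since $c$ is a
coordinate system on the variety, the linear terms of $\tau$ give a basis of
the derivations $\K\to\LL$. Thus, for any transcendence basis $y_l$ of $\K$,
the elements $\tau(y_l)-y_l$ are formal coordinates in $\LL[[c,c']]$.

We need one more consequence of translation invariance.

\begin{lemma}\label{lattice}
Let $V$ be a finite dimensional complex vector space, and let $\Lambda$ be the
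$\OO$-span of a basis of $\LL\otimes V$. Suppose that for every null $Y\in\q$
there is a nilpotent endomorphism $Z_Y$ of $\CC\otimes V$ such that $\e Y+Z_Y$
preserves $\Lambda$. Then $\Lambda$ has a basis in $\CC\otimes V$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a matrix whose columns form a basis of $\Lambda$. Its entries
have a common denominator that is a unit of $\OO$. Apply the Gram--Schmidt
process to the rows of numerators, using the norms of Proposition \ref{limits}.
After this change of basis in $\CC\otimes V$, the entries of $\Phi$ lie in
$\OO$, and the rows of its residue $\bar\Phi$ are linearly independent over
$\C$.

By hypothesis, $\e Y\Phi+Z_Y\Phi=\Phi Q_Y$ for a matrix $Q_Y$ over $\OO$. So
$Z_Y\Phi$ has entries in $\OO$. By the independence of the rows, so does $Z_Y$.
Passing to limits, we find that the column space $W(z)$ of the meromorphic
matrix $\iota_\omega(\bar\Phi)$ satisfies
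\[
W(z+sY)=e^{-s\bar Z_Y}W(z),\qquad s\in\R.
\]
For fixed $z$, the space $W(z)$ is almost surely defined and has the generic
dimension. Indeed, laws are translation invariant, and a nonzero holomorphic
function vanishes only on a null subset of $z+\q$. The law of $W(z)$ is then
invariant under the unipotent flow $e^{s\bar Z_Y}$, so it is carried by the
fixed points. As the null vectors span $\q$, the space $W(z)$ is independent of
$z$. Since the rows are independent over $\C$, it is the whole space. Hence
$\Phi$ is invertible over $\OO$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $n\ge3$, let $\Gamma$ be a cocompact lattice in the isometry group of
$\Hn$, and let $\rho\colon\Gamma\to O(N)$ be a representation. Then every
$\rho$-equivariant eigenmap $f\colon\Hn\to\Sp^{N-1}$ is constant.
\end{theorem}

\begin{proof}
Suppose that $f$ is not constant. Replace $\R^N$ by the span of the image of
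$f$, and $\Gamma$ by the preimage in $G$ of its orientation preserving
subgroup. We are then in the situation considered above. Let $R$ be as in
Proposition \ref{model}. The identity $|df|^2=\lambda$ reads
\begin{equation}\label{energy}
\sum_{i,\alpha}\frac{\mu_i}{\mu_1}(D_\alpha u_i)^2=\delta,\qquad
\delta=\frac{\lambda\e^2}{\mu_1}\in R\cap\Bbbk,\quad\delta\ne0.
\end{equation}

There is a resolution of $\operatorname{Spec}R$ on which $\delta$ defines a
divisor with simple normal crossings, and to which every derivation of $R$ that
kills $\delta$ lifts. Indeed, derivations extend to the normalization
\cite{Se}, and then to its functorial log resolution (see
\cite[Chapter 3]{Ko} and \cite[\S4]{GKK}). By properness, $\OO$ has a center on
this resolution. Let $R'\subset\OO$ be the coordinate ring of a small affine
neighborhood of the center. It contains $R$ and is stable under $\h$ and
$\e\q$. It has \'etale coordinates $y_l$ in which $\delta$ is a unit times a
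monomial. Fix $r\ge2$ greater than the degree of this monomial, and put
\[
V=\C[[c,c']]/(c,c')^r,\qquad \xi_l=\tau(y_l)-y_l.
\]

Let $\Lambda\subset\LL\otimes V$ be the $\OO$-algebra spanned by $\tau(R')$. By
Taylor's formula, the monomials of degree less than $r$ in the $\xi_l$ form a
basis of $\Lambda$. For $Y\in\q$, set
\[
Z_Y=\e Y_*+(\tau(\e)-\e)\hat Y.
\]
This is an endomorphism of $\CC\otimes V$, because $\tau(\e)-\e$ lies in the
ideal $(c')$. By \eqref{tau},
\[
(\e Y+Z_Y)\tau(a)=\tau(\e Ya),
\]
so $\e Y+Z_Y$ preserves $\Lambda$. If $Y$ is null, then it is a nilpotent
element of $\g$. So $Y_*$ is nilpotent, and it preserves the degree in $c'$,
while the second term of $Z_Y$ raises that degree. Thus $Z_Y$ is nilpotent.

By Lemma \ref{lattice}, the subring $\Lambda_0=\Lambda\cap(\CC\otimes V)$
contains a basis of $\Lambda$. For $Y\in\h$, the operator $Y+Y_*$ preserves
$\Lambda$, so $Y_*$ preserves $\Lambda_0$. Reducing modulo the maximal ideal of
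$\OO$, we obtain from $\Lambda_0$ a finite dimensional local $\C$-algebra
$\bar V$ with an action of $\h$ by derivations. We also obtain an
$\h$-equivariant homomorphism
\[
\bar\tau\colon R'\to\bar\LL\otimes\bar V=\bar\LL[\xi]/(\xi)^r.
\]
It maps $R'\cap\Bbbk$ into $\bar V$, and it maps each $D_\alpha u_i$ into
$\bar\M\otimes\bar V$.

Since $\h$ is semisimple, $\bar V$ is the truncated symmetric algebra of an
$\h$-module $W$. Let $V'$ be the truncated symmetric algebra of the invariants
$W^{\h}$, and let $\pi\colon\bar V\to V'$ be the homomorphism induced by the
equivariant projection $W\to W^{\h}$.

We claim that $\pi\bar\tau(\delta)\ne0$. Since $\delta$ is a unit times a
monomial, the term of lowest degree of $\bar\tau(\delta)$ is a nonzero scalar
times a product of fewer than $r$ linear forms over $\bar\LL$. This term is
$\h$-invariant. So $\h$ preserves the line spanned by each factor, and it kills
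each factor because $\h=[\h,\h]$. Hence the term survives in $V'$, which proves
the claim.

For each $i$, the $D_\alpha u_i$ span an $\h$-module with no trivial summand,
whereas $\h$ acts trivially on $V'$. Therefore
\[
\pi\bar\tau(D_\alpha u_i)\in(\h\bar\M)\otimes V'.
\]
Apply $\pi\bar\tau$ to \eqref{energy}, and then a linear functional on $V'$
that takes the value one on $\pi\bar\tau(\delta)$. We find that $1$ lies in the
ideal of $\bar\M$ generated by $\h\bar\M$. This contradicts Proposition
\ref{proper}.
\end{proof}

\section{Global consequences}

We now answer the question of the introduction.

\begin{theorem}\label{constant}
Let $M^n$, $n\ge2$, be a complete Riemannian manifold of finite volume and
constant sectional curvature $K$. If $M$ admits an isometric minimal immersion
into a unit sphere, then
\[
K=0\quad\text{or}\quad K=\frac{n}{k(k+n-1)}\quad\text{for an integer }k\ge1.
\]
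All these values are attained by closed manifolds.
\end{theorem}

\begin{proof}
The immersion $f$ satisfies $\Delta f=-nf$. If $K>0$, then $n$ is an eigenvalue
of the round sphere of curvature $K$, which gives the stated values. They are
attained by the standard immersions \cite{dCW}, and $K=0$ is attained by the
Clifford torus.

Suppose that $K<0$. For $n=2$ this is excluded by \cite{Br}, and for closed $M$
with $n\ge3$ by Theorem \ref{main}. Otherwise, rescale the metric so that
$K=-1$ and $\Delta f=-\lambda f$ with $\lambda>0$. Then $M$ has a cusp, which
is finitely covered by $T^{n-1}\times[y_0,\infty)$ in the upper half-space
model. The mean $m(y)$ of $f$ over the torus at height $y$ is a bounded
solution of
\[
y^2m''-(n-2)ym'+\lambda m=0.
\]
Both exponents of this equation have positive real part, so $m=0$. But $|df|$
is constant and the diameters of the tori tend to zero. Hence $f\to0$ in the
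cusp, which is impossible.
\end{proof}

The equivariant form of Theorem \ref{main} covers further ambient spaces.

\begin{corollary}
A closed manifold of constant negative curvature and dimension $n\ge3$ admits
no isometric minimal immersion into a spherical space form, and no totally real
isometric minimal immersion into a complex projective space.
\end{corollary}

\begin{proof}
In the first case, lift the immersion to the universal covers. In the second,
the Hopf bundle pulls back to a flat bundle, so the universal cover has a
horizontal lift to the sphere. This lift is isometric and minimal \cite{Re},
and it is equivariant under a unitary character. In both cases Theorem
\ref{main} applies.
\end{proof}

A metric on a closed manifold is \emph{critical in its conformal class} for the
Laplace eigenvalue $\lambda_k$ if, along every analytic volume preserving
conformal deformation, the product of the two one-sided derivatives of
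$\lambda_k$ is nonpositive. El Soufi and Ilias \cite{EI} proved that such a
metric has finitely many $\lambda_k$-eigenfunctions whose squares sum to one.
So Theorem \ref{main} gives the following.

\begin{corollary}
The metric of a closed hyperbolic manifold of dimension $n\ge3$ is not critical
in its conformal class for any positive eigenvalue of the Laplacian.
\end{corollary}

\begin{remark}
By the argument of Lemma \ref{local}, the local problem concerns eigenmaps
defined on all of $\Hn$, with no equivariance. Our proof does not reach them,
because it needs the invariant measure on $\Gamma\backslash G$ and the
inequality \eqref{gap}. It remains open whether an open subset of $\Hn$,
$n\ge3$, admits an isometric minimal immersion into a sphere of finite
dimension.
\end{remark}

\end{document}
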